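# Molecular chaos for all times in a dilute gas of hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ hard spheres in a periodic box in the Boltzmann–Grad scaling. Positions and velocities are in equilibrium, but each sphere carries an internal state, which may be far from equilibrium and which changes in collisions by a deterministic rule. We prove three results.

*I. Molecular chaos.* The collision statistics factorize, up to a power of the diameter, on time windows that begin arbitrarily late.

*II. Nonlinear.* For reversible reactions such as $A+B\rightleftharpoons C+D$, the gas follows the nonlinear Boltzmann equation uniformly in $t\in[0,\infty)$.

*III. Linear.* A tagged sphere follows the linear Boltzmann equation uniformly in $t\in[0,\infty)$, with a polynomial rate.

The proof rests on an entropy inequality: given its entire coarse-grained past, the deterministic gas behaves like a gas driven by a small noise.

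## 1. Introduction

Boltzmann's equation predicts that a gas in a closed box approaches equilibrium and stays there. Derivations from Newton's laws do not reach this far. They cover a time interval that is fixed, or grows slowly with $N$, and say nothing about later times. Collisions create correlations, the reversible dynamics never erases them, and nothing obvious prevents them from eventually spoiling molecular chaos.

Lanford proved convergence for a fraction of a mean free time [14]. Illner and Pulvirenti treated all times for a thin cloud expanding into vacuum, where collisions die out [13]. Denlinger isolated a one-sided notion of chaos which reproduces itself, so that convergence holds on any fixed interval on which a priori bounds are known [9]. Deng, Hani and Ma obtained convergence on the whole lifespan of a regular solution [7], and this has been extended to short-range potentials [8, 19].

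Several other lines of work bear on long times.

- *Tagged particles.* For a tagged sphere in an equilibrium gas, the a priori bounds are free. The linear Boltzmann equation was derived for fixed times in [3], and up to times of order a power of $\log\log N$ in [4]. Better rates were obtained in [11].
- *Simplified backgrounds.* If the scatterers are fixed, or do not interact with each other, one can reach times polynomial in the inverse diameter [16, 17].
- *Ergodic theory.* For fixed $N$ the hard sphere flow is ergodic [22], but no time scale is known as a function of $N$.
- *Noise.* A random perturbation makes long times accessible [18], but changes the model.

**Our goal is to remove the restriction on time.** We do so for spheres with internal states, a thermoneutral version of the reacting spheres of [24]. The model contains the tagged particle as a special case. It also contains reversible dynamics whose kinetic equation is nonlinear and whose data have relative entropy of order $N$. We assume throughout that positions and velocities are in equilibrium. Uniform convergence for data out of mechanical equilibrium remains open.

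**Organization of the paper.** Section 2 states the results and describes the proof. Section 3 collects static estimates. Sections 4–6 show that collisions produce fresh randomness, even given the infinite past. Sections 7 and 8 deduce molecular chaos, and Section 9 contains the convergence proof. Appendix A treats the limit equations.

## 2. Statement of main results

### 2.1. The model

Let $d\ge2$, $L\ge1$ and $\Lambda=(\mathbb R/L\mathbb Z)^d$. We consider $N$ spheres of diameter $\varepsilon$ in $\Lambda$, where $N\varepsilon^{d-1}=L^d$. Write $z_i=(x_i,v_i)$ and $Z=(X,V)=(z_i)_{i\le N}$. The law of $Z(0)$ is the Gibbs measure, with density proportional to $\prod_iM(v_i)$ on non-overlapping configurations, where $M$ is the standard Maxwellian. Almost surely the flow exists for all times, and its collisions are binary, non-grazing and isolated in time [2]. We set
$$B=((v-v_*)\cdot\omega)_+,\qquad v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v+v_*-v'.$$

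Each sphere has a state $s_i$ in a finite set $\Sigma$. We fix a *rule* $R:\Sigma^2\to\Sigma$. A collision replaces the states $(s,s_*)$ by $(s',s_*')=(R(s,s_*),R(s_*,s))$. Given $Z(0)$, the initial states are independent, and $s_i(0)=s$ with probability $g^0_s(z_i(0))$. The empirical measures are
$$\pi_s(t)=\varepsilon^{d-1}\sum_{i:\,s_i(t)=s}\delta_{z_i(t)}.$$
The corresponding Boltzmann equation is
$$(\partial_t+v\cdot\nabla_x)f_s=\iint B\Big[\sum_{R(a,b)=s}f_a(v')f_b(v_*')-\sum_bf_s(v)f_b(v_*)\Big]d\omega\,dv_*.\tag{2.1}$$
By a *solution* we mean a weak solution with $f_s\ge0$ and $\sum_sf_s=M$. We denote by $f(t)$ the unique solution with data $g^0_sM$.

### 2.2. Molecular chaos

Fix a smooth probability density $\rho$ supported in $\{\frac12\le|y|\le1\}$.

**Theorem 2.1.** *There are $\gamma,\kappa>0$, depending only on $d$, such that the following holds for every rule and all small $\varepsilon$. Put $T=\varepsilon^{-\gamma}$ and $\rho_\varepsilon(y)=\varepsilon^{-\kappa d}\rho(\varepsilon^{-\kappa}y)$. Assume that $L\le T$ and $\operatorname{Lip}g^0\le T$. Let $\phi_{s,s_*}(t,x,v,v')$ satisfy $|\phi|\le1$ and $|\nabla\phi|\le T(1+|v|+|v'|)$. Then for **every** interval $I\subset[0,\infty)$ of length at most $T$,*
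$$\mathbb E\,\Big|\,\varepsilon^{d-1}\sum_{(t,i,j)}\phi_{s_i,s_j}(t,x_i,v_i,v_i')-\sum_{s,s_*}\int_I\!\int\rho_\varepsilon(x-x_*)B\,\phi_{s,s_*}\,d\omega\,\pi_s(t,dz)\,\pi_{s_*}(t,dz_*)\,dt\,\Big|\le\varepsilon^\gamma .$$
*The first sum runs over collisions of ordered pairs $(i,j)$ at times $t\in I$, with incoming states $s_i,s_j$.*

### 2.3. Convergence for all times

Call the rule *reversible* if $(s,s_*)\mapsto(s',s_*')$ is an involution fixing the diagonal. The microscopic dynamics is then time reversible. A *conserved quantity* is $\sum_s\theta_s\int f_s$, where $\theta_s+\theta_{s_*}=\theta_{s'}+\theta_{s_*'}$ for all $s,s_*$. An *equilibrium* is $(n_sM)_s$, where $n$ is a probability vector with $n_sn_{s_*}=n_{s'}n_{s_*'}$ for all $s,s_*$.

**Theorem 2.2.** *Fix $L$ and Lipschitz data $g^0$.*

*(i) For any rule and any times $t_\varepsilon\to\infty$, the processes $\pi(t_\varepsilon+\cdot)$ are tight. Every limit point is almost surely a solution of (2.1) on all of $\mathbb R$.*

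*(ii) Suppose that the rule is reversible, and that exactly one equilibrium has the conserved quantities of the data. Then for every bounded continuous $\psi$ and every $s$,*
$$\lim_{\varepsilon\to0}\ \sup_{t\ge0}\ \mathbb E\,\big|\langle\pi_s(t)-f_s(t),\psi\rangle\big|=0 .$$

For $A+B\rightleftharpoons C+D$ the hypothesis of (ii) holds for all data, because $n_An_B-n_Cn_D$ is strictly monotone along the reaction.

**Theorem 2.3.** *Let $R(s,s_*)=s$, so that (2.1) is the linear Boltzmann equation. If $L\le\varepsilon^{-\gamma/4}$, $\operatorname{Lip}g^0\le\varepsilon^{-\gamma}$ and $\|\psi\|_{W^{1,\infty}}\le1$, then for small $\varepsilon$*
$$\sup_{t\ge0}\ \mathbb E\,\big|\langle\pi_s(t)-f_s(t),\psi\rangle\big|\le C\varepsilon^{\gamma}.$$

Here $\mathbb E\pi_s(t)$ is, up to normalization, the law of a tagged sphere with initial density proportional to $g_s^0M$, as in [3, 4].

*Remark.* The supremum cannot be moved inside the expectation, by Poincaré recurrence. The theorems say that no prescribed time, however large, is likely to see a recurrence.

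### 2.4. Ideas of the proof

We add to the true trajectory the solution of the linearized equations with a random source and with boundary conditions at both ends. The Jacobian of this boundary value problem cancels the Jacobian in a lower bound for the dynamical entropy. As a result, the source looks like fresh noise to an observer who knows the whole past. The noise is much smaller than $\varepsilon$, but one collision amplifies it to a deflection much larger than $\varepsilon$. A martingale argument then turns this randomness into molecular chaos.

The convexity properties in Section 4 are classical [5, 23], and Proposition 4.3 is a version of one half of Pesin's formula [21]. The comparison of a chaotic flow with a noisy one is in the spirit of Ornstein and Weiss [20]. The recursion in Section 7 is of a kind familiar from sparse random graphs [1].

## 3. Notation and equilibrium estimates

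Put $h=\varepsilon^{\gamma_1}$, $\delta=\varepsilon^{\gamma_2}$ and $\kappa=8\gamma_2$. We choose $\gamma_2$, then $\gamma_1$, then $\gamma$ so small that
$$\delta^{-C}\le\varepsilon^{-1/100},\qquad h^{-C}\le\delta^{-1/100},\qquad T^C\le h^{-1/100}$$
for all exponents $C=C(d)$ occurring below. We write $a\lesssim b$ for $a\le T^Cb$.

An event is *negligible* if its probability is $O(\varepsilon^P)$ for every $P$. We discard such events without comment when the variables concerned have second moments polynomial in $1/\varepsilon$. In particular, all speeds at a given time may be assumed to be at most $T$.

Let $\mathfrak m(dz)=\varepsilon^{1-d}M(v)\,dx\,dv$, a measure of mass $N$. Put $\nu[f](v)=\iint Bf(v_*)\,d\omega\,dv_*$, $\nu=\nu[M]$ and $\nu_0=\inf\nu>0$. Let
$$t_k=kh,\qquad m_0=\lceil(d+3)\log T/(\nu_0h)\rceil,\qquad\tau=m_0h.$$
Square brackets $[\,\cdot\,]$ denote rounding down to a grid of mesh $h^2$.

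**Lemma 3.1.** *Condition on the phase points of at most $\varepsilon^{1/2}N$ particles, and on the absence of other particles from a set $S$ with $\mathfrak m(S)\le\varepsilon^{1/2}N$. The $j$-point correlation function of the remaining particles, relative to $\mathfrak m^{\otimes j}$, is at most $(1+C\varepsilon^{1/2})^j$. For fixed $j$, it is $1+O(\varepsilon^{1/2})$ at points outside $S$ which create no overlap.*

*Proof.* Given all the others, a particle is distributed according to $\mathfrak m$ off a set of measure $O(\varepsilon^{1/2}N)$. This gives the upper bound. It follows that $j$ given balls of radius $\varepsilon$ are empty with probability $1-O(j\varepsilon)$, which gives the lower bound. ∎

Taking exponential moments, we find that outside a negligible event
$$\sup_x\ \varepsilon^{d-1}\sum_j(1+|v_j|)\,\mathbf 1_{|x_j-x|\le2\delta^8}\le C\delta^{8d}.\tag{3.1}$$
The same holds after free transport for a given time.

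A *line* is a phase point together with its free trajectory. The line $z$ *crosses* $z_*$ at time $t$ if $x_*+tv_*=x+tv+\varepsilon\omega$ with $|\omega|=1$ and $B>0$. Counting multiplicities,
$$\mathfrak m(dz_*)=B\,M(v_*)\,dt\,d\omega\,dv_*.\tag{3.2}$$
The crossing has *step* $m$ if $t\in[t_m,t_{m+1})$, and its *mark* is $c=[v'-v]$. We write $z\sim_{m,c}z_*$, or just $z\sim_mz_*$. Only steps $-1\le m\le m_0$ are considered. We put $u=v-v_*$, and call the component $\beta$ of $\omega$ orthogonal to $u$ the impact parameter.

Fix a vector $y$ with $\frac12\delta^8\le|y|\le\delta^8$. All estimates are uniform in $y$. A *link* from $i$ to $j$ is a crossing of $z_i$ either with $z_j$ (a *true* link, of sign $+$) or with the translate $z_j+y$ (a *ghost* link, of sign $-$).

**Lemma 3.2.** *Let $z_1,z_2$ be lines with speeds $\lesssim1$, at distance $D(t)$ at time $t$.*

*(i) The lines which cross $z_1$ at a time in $J$, and pass within $\varepsilon$ of $z_2$ during $[-h,2\tau]$, have measure $\lesssim\int_J\min(1,\varepsilon/D(t))^{d-1}dt$. This is $\lesssim\varepsilon^{1/4}$ if $|v_1-v_2|\ge\varepsilon^{3/4}$ or $z_2=z_1\pm y$. The lines which cross $z_1$ twice have measure $\lesssim\varepsilon$.*

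*(ii) Call two lines marginal if their list of steps and marks can be changed by moving each phase point by at most $\varepsilon\delta^4$. The lines marginal with $z_1$ have measure at most $h^{-C}\delta$.*

*Proof.* (i) In (3.2), the vector $v_*-v_2$ must lie within an angle $C\varepsilon/D(t)$ of one of $\lesssim1$ directions, corresponding to the periodic images of $z_2$. A second crossing of $z_1$ confines $v_*-v_1$ in the same way, with angle $C\varepsilon$.

(ii) The lines must come within $2\varepsilon$. If $|u|\ge\delta$ and $\big||\beta|-1\big|\ge\delta$, the perturbation neither creates nor destroys a crossing, and it changes the crossing time and $v'-v$ by less than $\delta$. So either one of these two inequalities fails, or the time or the increment is within $\delta$ of a cell boundary. Each case has the stated measure. ∎

A *chain* is a sequence of true links $i\sim_{m_1}i_1\sim_{m_2}i_2\cdots$ with $m_1>m_2>\cdots$.

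**Lemma 3.3.** *Outside a negligible event, every particle has $\lesssim1$ links, reaches $\lesssim1$ particles by chains, and is reached from $\lesssim1$ particles.*

*Proof.* For each particle reached from $i$, choose a chain whose last step is maximal, and call the preceding particle its parent. This defines a tree in which steps decrease away from $i$. Any $P$ vertices lie in a subtree made of $P$ paths, of lengths $l_1,\dots,l_P$, each attached to an earlier vertex.

By (3.2), an edge of given step has weight at most $Ch(1+|v|)(1+|v_*|)$, and all but $P$ vertices of the subtree have degree at most two. By Lemma 3.1, the $P$-th moment of the size of the tree is at most
$$C_P\sum_{l_1,\dots,l_P}(1+l_1+\dots+l_P)^P\prod_a\frac{(C\tau)^{l_a}}{l_a!}\le C_PT^{CP}.$$
Apply Markov's inequality. The other assertions follow in the same way. ∎

In the *Poisson tree* of a line, the children of the root form a Poisson process with intensity (3.2) on a prescribed range of steps. A vertex attached at step $m$ has independent children of the same kind at steps less than $m$.

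**Lemma 3.4.** *Condition on at most six particles, and fix at most four further lines, all with speeds $\lesssim1$. Choose some of these lines as roots. Assume that the velocity of each root differs by at least $\varepsilon^{3/4}$ from those of the other given lines. Then, up to a total variation error $\lesssim\varepsilon^{1/4}$, the chains from the roots through the remaining particles form independent Poisson trees. Moreover, the particles so found have no further crossings with each other or with the given lines.*

*Proof.* Grow the Poisson trees one vertex at a time. By the preceding moment bound they have $\lesssim1$ vertices. New velocities have intensity $\lesssim1$ with respect to Lebesgue measure. Hence, by Lemma 3.2(i) and except with probability $\lesssim\varepsilon^{1/4}$, each new vertex has a velocity $\varepsilon^{3/4}$-separated from the earlier ones and makes no extra crossing.

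Reveal the Gibbs configuration in the same order. The set of lines inspected at each stage meets the previously inspected sets and the excluded balls in measure $\lesssim\varepsilon^{1/4}$. Cut the rest into very small pieces and reveal them successively. By Lemma 3.1 with $j=1,2$, a piece of measure $\eta$ can be coupled with its Poisson counterpart with error $O(\varepsilon^{1/2}\eta+\eta^2)$. Sum over the pieces. ∎

A pair is *active* at time $t_k$ if it crosses in step $0$, its speeds are at most $T$, $|u|\ge h^2$, $|\beta|\le1-h^2$, and the crossing time lies in $[h^3,h-h^3]$. A particle is *free* in step $k$ if it has no collision in $[t_k,t_{k+1}]$ and no true link of step $0$ in $Z(t_k)$. It is *regular* if it is free, or belongs to an active pair whose members have no other such collision or link.

**Lemma 3.5.** *The expected number of irregular particles in a step is $\lesssim Nh^2$. So is the expected number of their collisions in that step.*

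*Proof.* Call a collision *crowded* if one of its particles has another collision within time $h$. The intensity of collisions is the flux of the Gibbs measure through the boundary of phase space. For the pair $(1,2)$, this flux is at most $CN^{-2}BM(v_2)\,\mathfrak m(dz_1)\,dv_2\,d\omega$ times the Gibbs measure of the other $N-2$ spheres.

Until they meet $1$ or $2$, those spheres evolve on their own, with a stationary and translation invariant law. By the formula for the volume of a tube, they come within $\varepsilon$ of a given line during a time $h$ with probability at most $Ch(1+|v|)$. A second collision of $1$ with $2$ around the torus requires a negligible velocity event. Hence there are $O(Nh^2)$ crowded collisions per step on average.

The same bound holds for collisions violating the conditions on active pairs. By Lemma 3.1, it also holds for particles in components of size at least three in the graph of true links of step $0$. An irregular particle is involved in one of these events, or is linked to a particle that is. ∎

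## 4. Consequences of convexity

We lift trajectories to $\mathbb R^d$. An *itinerary* lists, for each particle, its successive partners and the lattice vectors identifying the periodic images that it hits.

**Lemma 4.1.** *A trajectory is determined by its itinerary and its initial and final positions.*

*Proof.* Regard the collision times, and the positions $x_{c,i},x_{c,j}$ at each collision $c$, as variables. Require that times increase along each particle and that $|x_{c,i}-x_{c,j}-e_c|\le\varepsilon$, where $e_c$ is the lattice vector. This is a convex set. On it, the action $\sum|\Delta x|^2/(2\Delta t)$, summed over free flights, is convex.

At a true trajectory, the derivatives with respect to the times vanish by conservation of energy. Write $x_{c,i}-x_{c,j}-e_c=\varepsilon n_c$. The impulse on $i$ is $a_cn_c$ with $a_c>0$. The derivative of the action in the direction of a second trajectory is therefore $\varepsilon\sum_ca_c(1-n_c\cdot\tilde n_c)\ge0$.

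By symmetry, the action is constant on the segment joining the two trajectories. Each term is then affine on this segment, which forces $\Delta x/\Delta t$ to be constant. In particular the initial velocities agree. ∎

A solution $(p,w)\in\mathbb R^{dN}\times\mathbb R^{dN}$ of the linearized flow satisfies $\dot p=w$ and $\dot w=0$ between collisions. At a collision only the components of the two colliding particles change, $|p|$ is conserved, and $p\cdot w$ does not decrease [23]. Thus $|p|$ is convex in time, and
$$\big[p\cdot w\big]_a^b\ge\int_a^b|w|^2,\qquad\big||p(b)|-|p(a)|\big|\le\int_a^b|w|.\tag{4.1}$$
Let $J(a,b)=|\det\partial X(b)/\partial V(a)|$.

**Lemma 4.2.** *The ratio $J(a,b)/(b-a)^{dN}$ is at least one, and it is supermultiplicative over adjacent intervals.*

*Proof.* If $p(a)=0$, convexity gives $|p(b)|\ge(b-a)|w(a)|$. This proves the first claim.

Let $\begin{pmatrix}a_r&b_r\\c_r&d_r\end{pmatrix}$, $r=1,2$, be the tangent maps of adjacent intervals of lengths $T_r$. The upper right block of their composition is $b_2(b_2^{-1}a_2+d_1b_1^{-1})b_1$. Apply (4.1) to solutions for which $p$ vanishes at an outer endpoint. This gives $p\cdot d_1b_1^{-1}p\ge|p|^2/T_1$ and $p\cdot b_2^{-1}a_2p\ge|p|^2/T_2$. Hence all singular values of the middle factor are at least $1/T_1+1/T_2$. ∎

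We now define the coarse-grained history. Write $s_i(0)=\sigma(z_i(0),U_i)$, where the $U_i$ are independent uniform variables and $\sigma(z,\cdot)$ is the quantile function of $g^0(z)$.

- $\Gamma_k$ lists, for the configuration $Z(t_k)$, all $[z_i]$, all $\sigma(z_i,U_i)$, and all links of steps $0,\dots,m_0$ with their marks.
- $E_k$ lists the particles that are irregular in step $k$. For each, it gives the successive partners, and the rounded displacement since $t_k$ at each collision and at $t_{k+1}$.

The process $\Omega_k=(\Gamma_k,E_k)$, $k\in\mathbb Z$, is stationary. An entry of $E_k$ can be coded in $C\log(2+\varepsilon^{-1}+|V|)$ bits. Lemma 3.5 and the Gaussian tail of the collision flux therefore give $\mathsf H(E_k)\lesssim Nh^2$, where $\mathsf H$ is Shannon entropy. Also $\mathsf H(\Gamma_k)<\infty$.

Let $\mathcal P$ be the $\sigma$-field generated by $U$ and $(\Omega_l)_{l<0}$. Let $\mathcal G_k$ be generated by $U$, $(\Omega_l)_{l<k}$ and $\Gamma_k$. For $k\ge0$, the states $s_i(t_k)$ are $\mathcal G_k$-measurable.

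**Proposition 4.3.** *For every $n\ge1$,*
$$\mathsf H(\Omega_0,\dots,\Omega_{n-1}\mid\mathcal P)\ge\mathbb E\log J(0,t_n)-dN\log t_n .$$

*Proof.* Fix $U$ and $X(0)$. The history up to $t_k$ determines the itinerary. Together with $X(t_k)\in\Lambda^N$, it also determines the lifted final positions. By Lemma 4.1, the map
$$V(0)\mapsto(X(t_k),\Omega_0,\dots,\Omega_{k-1})$$
is injective off a null set, and its Jacobian is $J(0,t_k)$. The entropy of the image is thus the entropy of $M^{\otimes N}$ plus $\mathbb E\log J(0,t_k)$. It is at most $dN\log L+\mathsf H(\Omega_0,\dots,\Omega_{k-1}\mid U)$.

Take $k=jn$, apply Lemma 4.2, divide by $j$ and let $j\to\infty$. The entropy rate of a stationary process is its entropy conditional on the past. ∎

## 5. Shadowing by a noisy trajectory

Let $n=\lceil h^{-2}\rceil$. Take independent variables $\xi_{k,i}=(\xi^x_{k,i},\xi^v_{k,i})\in\mathbb R^{2d}$, for $0\le k\le n$ and $i\le N$, with density
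$$\mathfrak g(\xi)\propto e^{-|\xi|/(\varepsilon\delta^6)}.$$
Let $W=(p,w)$ solve the linearized flow along $Z(t)$ between the times $t_k$, subject to
$$W_k-W_k^-=\xi_k\quad(1\le k\le n),\qquad p_0=\xi_0^x,\qquad p_n^-=\xi_0^v.$$
Here $W_k$ and $W_k^-$ are the right and left limits at $t_k$.

The map $(W_0,\dots,W_n)\mapsto(W_0,\xi_1,\dots,\xi_n)$ is unipotent. Hence $(W_k)_k\mapsto\xi$ has determinant $\pm J(0,t_n)$, and $W$ is well defined. Put $Y_k=Z(t_k)+W_k$, with the lift starting in $[0,L)^{dN}$. Writing $\mathsf S$ for differential entropy, we have
$$\mathsf S(Y\mid Z)=\mathsf S(\xi)-\mathbb E\log J(0,t_n).\tag{5.1}$$

**Lemma 5.1.** *With probability $1-O(h^3)$,*
$$\sum_{k,i}(|W_{k,i}|+|\xi_{k,i}|)\le h^{-C}N\varepsilon\delta^6.$$
*Moreover $\mathbb E|Y|^{1/2}\le\varepsilon^{-C}$.*

*Proof.* For $k\ge1$, let $\theta_{k,i}$ be the time elapsed at $t_k$ since the last collision of $i$. Let $\theta_{0,i}$ be the time until its first collision. Cap all these times at $h$, and put
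$$S=\sum_{k,i}\theta_{k,i}^{-1},\qquad r=\max_{k,i}|\xi_{k,i}|,\qquad\mathcal I^2=\int_0^{t_n}|w|^2.$$
By Cauchy–Schwarz and (4.1),
$$\sum_i|w_{0,i}|+\sum_{k\ge1,\,i}|w^-_{k,i}|\le\sqrt{2S}\,\mathcal I,\qquad\sup|p|\le\sqrt{t_n}\,\mathcal I+(n+1)\sqrt N\,r .$$
At $t_k$ the quantity $p\cdot w$ jumps by $\xi_k^x\cdot w_k^-+p_k\cdot\xi_k^v$. So (4.1) and the boundary conditions give
$$\mathcal I^2\le r\sqrt{2S}\,\mathcal I+n\sqrt N\,r\sup|p|.$$
Since $S\ge N$, we obtain $\mathcal I\le h^{-C}r\sqrt S$, and then $\sum|W_{k,i}|\le h^{-C}rS$.

By stationarity, $\mathbb P(\theta_{k,i}<x)\le Cx$ for $x<h$. With probability $1-O(\varepsilon)$, all $\theta_{k,i}$ therefore exceed $\varepsilon/(Nn)$. The expectation of $S$ on this event is $O(Nh^{-3})$. Hence $S\le Nh^{-6}$ with probability $1-O(h^3)$. Also $r\lesssim\varepsilon\delta^6$ outside a negligible event. The last claim follows from $S^{1/2}\le\sum\theta_{k,i}^{-1/2}$. ∎

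Let $\Phi$ denote the two-body flow over time $h$. Its derivatives are very large, but it is almost linear along directions that it does not expand.

**Lemma 5.2.** *Let $\mathbf z=(z_i,z_j)$ be active, and suppose that $|W|$ and $|D\Phi(\mathbf z)W|$ are at most $C\varepsilon\delta^5$. Then*
$$|\Phi(\mathbf z+W)-\Phi(\mathbf z)-D\Phi(\mathbf z)W|\le h^{-C}\varepsilon\delta^{10}.$$
*For every shift $\zeta$ of $x_i$ with $|\zeta|\le\varepsilon\delta^7$,*
$$|\Phi(\mathbf z+W+\zeta)-\Phi(\mathbf z+\zeta)|\le h^{-C}\varepsilon\delta^5 .$$

*Proof.* The vector $\varepsilon\beta(\mathbf z)$ is the component of $x_j-x_i$ orthogonal to $u$, and $\omega=\beta+\sqrt{1-|\beta|^2}\,u/|u|$. Thus $\Phi(\mathbf z)=F(\mathbf z,\beta(\mathbf z))$, where $F$ and $\varepsilon\beta$ have first and second derivatives bounded by $h^{-C}$.

Since $v_i-v_i'=(u\cdot\omega)\omega$, we may also express $\beta$ as a function of $(v_i,v_j,v_i')$ with derivative bounded by $h^{-C}$. The hypothesis therefore gives $|D\beta\,W|\le h^{-C}\varepsilon\delta^5$. The second order remainder in $\beta$ is at most $h^{-C}|W|^2/\varepsilon$. Taylor's formula for $F$ proves the first estimate.

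The shift changes $\beta(\mathbf z+W)-\beta(\mathbf z)$ by at most $h^{-C}|W||\zeta|/\varepsilon$. This proves the second. ∎

We *flag* all particles at time $0$. At a time $k\ge1$ we flag $i$ if it is irregular in step $k-1$, or if one of $W_{k-1},W_k,\xi_k$ exceeds $\varepsilon\delta^5$ at $i$ or at its partner in that step. By Lemmas 3.5 and 5.1, the expected total number of flags is $\lesssim Nnh^2$.

For unflagged $i$, obtain $\tilde z_{k,i}$ from $Y_{k-1}$ by the free flow, or by $\Phi$ if $i$ has a partner. Put $\hat\xi_{k,i}=Y_{k,i}-\tilde z_{k,i}$. By Lemma 5.2,
$$|\hat\xi_{k,i}-\xi_{k,i}|\le h^2\varepsilon\delta^6,\qquad|\tilde z_{k,i}-z_i(t_k)|\le3\varepsilon\delta^5.\tag{5.2}$$
Consequently $\Gamma_k$ can be read off from $\tilde z_k$, except for entries that involve a flagged particle, a marginal pair, or a point within $\varepsilon$ of a discontinuity of $[\,\cdot\,]$ or $\sigma(\cdot,U_i)$.

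Let $\Theta$ list the flags, the $E_k$, and the correct values of these exceptional entries. By Lemmas 3.2(ii) and 3.3,
$$\mathsf H(\Theta)\lesssim Nnh^2.\tag{5.3}$$
Let $\mathcal F_k$ be generated by $\mathcal P,\Theta,Y_0,\dots,Y_{k-1}$. Partners of regular particles are visible in $\Gamma_{k-1}$. By induction, $\tilde z_k$ and $\Gamma_k$ are therefore $\mathcal F_k$-measurable, and $\mathcal G_k\subset\mathcal F_k$.

**Proposition 5.3.** *Let $e_k$ be the relative entropy of the conditional law of $(\hat\xi_{k,i})_{i\text{ unflagged}}$, given $\mathcal F_k$, with respect to the product of the densities $\mathfrak g$. Then*
$$\sum_{k=1}^n\mathbb E\,e_k\lesssim Nnh^2.$$

*Proof.* Given $U$, the history $(\Omega_0,\dots,\Omega_{n-1})$ is a function of $Z$, and also a function of $(Y,\Theta)$. The mutual information of $Y$ and $Z$ given $\mathcal P$ is therefore at least $\mathsf H(\Omega_0,\dots,\Omega_{n-1}\mid\mathcal P)-\mathsf H(\Theta)$. We add (5.1) and use Proposition 4.3. The Jacobians cancel, and we obtain
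$$\mathsf S(Y\mid\mathcal P,\Theta)\ge\mathsf S(\xi)-dN\log t_n-2\mathsf H(\Theta).\tag{5.4}$$

Given $U$ and $\Theta$, define a probability density $Q$ for $Y$ by drawing $Y_0,Y_1,\dots$ successively, with independent coordinates at each time. An unflagged coordinate has density $\mathfrak g(\cdot-\tilde z_{k,i})$, with any convention where the recipe for $\tilde z$ makes no sense. A flagged coordinate has density proportional to $(1+|\cdot|)^{-2d-1}$.

By (5.2), an unflagged coordinate contributes at most $-\log\mathfrak g(\xi_{k,i})+h^2$ to $-\log Q(Y)$. A flagged one contributes at most $-\log\mathfrak g(\xi_{k,i})+C\log(\varepsilon^{-1}+|Y|)$. By Lemma 5.1,
$$-\mathbb E\log Q(Y)\le\mathsf S(\xi)+T^CNnh^2 .$$
Subtract (5.4). The conditional law of $Y$ given $(\mathcal P,\Theta)$ then has mean relative entropy $\lesssim Nnh^2$ with respect to $Q$. The chain rule completes the proof. ∎

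## 6. Randomness of the scattered lines

Let $\mathsf p=(i,j)$ be an ordered active pair at time $t_k$. The *ray* $b_{\mathsf p}(\zeta)$ is the line along which $i$ leaves the two-body collision when $x_i$ is replaced by $x_i+\zeta$. From now on, $\zeta$ is an independent uniform point of the ball of radius $\varepsilon\delta^7$.

Let $\Gamma(b)$ list the rounded phase point of a ray $b$ at $t_{k+1}$, and its marked links of steps $1,\dots,m_0$, in both directions, with particles other than $i,j$. As in Lemma 3.3, this list has length $\lesssim1$.

By (3.2), translation invariance and detailed balance, for each $\zeta$,
$$\text{the image of }\mathfrak m^{\otimes2}\text{ under }\mathsf p\mapsto b_{\mathsf p}(\zeta)\text{ is at most }h\nu\,\mathfrak m,\text{ with mass deficit }O(Nh^2).\tag{6.1}$$
With Lemma 3.1, it follows that the number of rays linked to a given particle has second moment $\lesssim h$. By Cauchy–Schwarz, for any random set $A$ of particles,
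$$\mathbb E\,\#\{\text{rays linked to }A\}\lesssim(Nh\,\mathbb E|A|)^{1/2}.\tag{6.2}$$

**Proposition 6.1.** *For every $k\in\mathbb Z$ and every $\mathcal G_k$-measurable family of functions $F_{\mathsf p}$ bounded by one,*
$$\Big|\mathbb E\sum_{\mathsf p\text{ active}}\big[F_{\mathsf p}(\Gamma(b_{\mathsf p}(0)))-F_{\mathsf p}(\Gamma(b_{\mathsf p}(\zeta)))\big]\Big|\lesssim Nh^{3/2}.$$

*Proof.* By stationarity, we may translate $F$ to each of the times $1\le k<n$ and average. At a cost $\lesssim Nh^2$, we keep only the pairs that are unflagged at times $k$ and $k+1$. As unordered pairs these are disjoint, and they form an $\mathcal F_k$-measurable set.

For such a pair, compute the list from the ray given by $\Phi(Y_{k,\mathsf p}+\zeta)$ and the unflagged lines $\tilde z_{k,\ell}$. By Lemma 5.2 and (5.2), the result is $\Gamma(b_{\mathsf p}(\zeta))$, unless that ray is linked to a flagged particle or has a marginal link or rounding. By (6.1), (6.2) and Lemma 3.2(ii), these exceptions cost $\lesssim Nh^{3/2}$ on average over $k$. The same is true for $\zeta=0$.

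Given $\mathcal F_k$, the computed list is a function of $(\hat\xi_{k,i}+(\zeta,0),\hat\xi_{k,j})$. The shift changes $\mathfrak g^{\otimes2}$ by $O(\delta)$ in total variation. Let $e_{k,\mathsf p}$ be the relative entropy of the conditional law of $(\hat\xi_{k,i},\hat\xi_{k,j})$ with respect to $\mathfrak g^{\otimes2}$. By Pinsker's inequality, the pair contributes at most $C(\delta+\sqrt{e_{k,\mathsf p}})$.

Relative entropy with respect to a product is superadditive, so $\sum_{\mathsf p}e_{k,\mathsf p}\le2e_k$. There are $O(Nh)$ pairs per step on average. Cauchy–Schwarz and Proposition 5.3 finish the proof. ∎

*Remark.* The estimate is the same for all $k$, and $F$ may depend on the infinite past. This is the source of uniformity in time.

## 7. Survival probabilities

A crossing becomes a collision only if both lines survive until it occurs. Put
$$\lambda_l=h\,\nu[M(1-e^{-lh\nu})].$$
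This is the expected probability of being hit in step $l$ by a particle whose current line is no longer the relevant one. Define recursively
$$q_i(m)=\prod_{0\le l<m}\Big[\big(1-\lambda_l([v_i])\big)_+\prod_{j\sim_l\,i}\big(1-q_j(l)\big)\Big],\tag{7.1}$$
where the inner product runs over true links. The numbers $q_i(m)\in[0,1]$ are functions of $\Gamma_k$. If $i$ has a true link of step $0$, then $q_i(m)=0$ for $m\ge1$. For a ray $b$, define $q_b(m)$ by the same formula, using $\Gamma(b)$ and starting from $l=1$.

**Lemma 7.1.** *On the Poisson tree of a line with velocity $|v|\lesssim1$, the mean $\bar q(v,m)$ of $q(m)$ satisfies $|\bar q(v,m)-e^{-mh\nu(v)}|\lesssim h$.*

*Proof.* Replace every factor $(1-\lambda_l([v]))_+$ by $e^{-\lambda_l(v)}$. There are $\lesssim1/h$ factors in the tree, and each changes by $\lesssim h^2$. For the modified recursion, Campbell's formula gives
$$\bar q(v,m)=\exp\Big(-\sum_{l<m}\big(\lambda_l+h\,\nu[M\bar q(\cdot,l)]\big)(v)\Big).$$
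By induction this equals $e^{-mh\nu(v)}$. Omitting $l=0$ at the root costs $\lesssim h$. ∎

For $1\le m\le m_0$, a mark $c$, a shift $y'\in\{0,\pm y\}$ and $\ell\notin\mathsf p$, put
$$K^{y'}_{\mathsf p\ell}=\mathbb P_\zeta\big(b_{\mathsf p}(\zeta)\sim_{m,c}z_\ell+y'\big),\qquad A^{y'}_{\mathsf p\ell}=\mathbb E_\zeta\big[q_{b_{\mathsf p}(\zeta)}(m)\,\mathbf 1_{b_{\mathsf p}(\zeta)\sim_{m,c}z_\ell+y'}\big].$$
Let $\bar A_{\mathsf p\ell}=e^{-mh\nu_{\mathsf p}}K^0_{\mathsf p\ell}$, where $\nu_{\mathsf p}$ is the value of $\nu$ on $b_{\mathsf p}(0)$. We use the cut norm
$$\|A\|_\square=\sup\Big\{\Big|\sum\alpha_{\mathsf p}\alpha'_\ell A_{\mathsf p\ell}\Big|:\ |\alpha_{\mathsf p}|,|\alpha'_\ell|\le1\Big\}.$$

**Lemma 7.2.** *We have*
$$\mathbb E\sum_{m,c}\|A^{y'}-\bar A\|_\square\lesssim Nh^2,\tag{7.2}$$
$$\mathbb E\sum_{m,\ell}\Big|\sum_{c,\mathsf p}\bar A_{\mathsf p\ell}-(\lambda_m-\lambda_{m-1})([v_\ell])\Big|\lesssim Nh^2.\tag{7.3}$$

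*Proof.* There are at most $h^{-C}$ relevant pairs $(m,c)$. An error of $Nh^{-C}\delta^{1/10}$ for each of them is therefore acceptable.

*Step 1: the entries are small.* The shift $\zeta$ changes $\beta$ by $\vartheta=-\zeta_\perp/\varepsilon$, where $|\vartheta|\le\delta^7$. The outgoing velocity is $\frac12(v_i+v_j)+\frac12|u|e$, with $e$ a unit vector. The map $\beta\mapsto e$ is a diffeomorphism, and it and its inverse have first and second derivatives bounded by $h^{-C}$ here.

Two rays from the same pair therefore have velocities at least $h^C|\vartheta-\vartheta'|$ apart. After the end of the step, their distance is at least $h^C|\vartheta-\vartheta'|-\varepsilon$. Lemma 3.2(i) gives
$$\int(K^{y'}_{\mathsf p\ell})^2\,\mathfrak m(dz_\ell)\le\delta^{-C}\varepsilon^{d-1}.\tag{7.4}$$
Since $L\le T$, we may delete all entries with $K^{y'}_{\mathsf p\ell}>K_0:=\delta^{-C'}/N$, at an expected cost of at most $N\delta$.

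*Step 2: replacing $q_b$ by its mean.* Define $a_{\mathsf p\ell}$ like the truncated $A^{y'}_{\mathsf p\ell}$, with $q_b-\bar q$ in place of $q_b$. Two applications of Cauchy–Schwarz give
$$\|a\|_\square^4\lesssim N^4\sum_{\mathsf p,\mathsf p',\ell,\ell'}a_{\mathsf p\ell}\,a_{\mathsf p'\ell}\,a_{\mathsf p\ell'}\,a_{\mathsf p'\ell'}.$$
Terms with a repeated particle contribute $\lesssim N^3K_0^4$ to the sum. In the other terms, condition on the six particles and the four shifts. Call the parameters generic if the four rays satisfy the hypothesis of Lemma 3.4 and their lists contain no link to the six particles other than the prescribed ones.

For generic parameters, the four centered factors are independent up to an error $\lesssim\varepsilon^{1/4}$. The expected contribution is thus $\lesssim N^4K_0^4\varepsilon^{1/4}$.

Each failure of genericity is a near coincidence of two velocities or an additional crossing, and involves at most two rays. Bound the $\zeta$-integrals of the other rays by $K_0$. Then integrate the remaining variables using (3.2), (6.1), Lemma 3.2(i) and the separation of rays in Step 1. The result is at most $\delta^{-C}\varepsilon^{1/4}$. Hence $\mathbb E\|a\|_\square\le N\delta^{-C}\varepsilon^{1/16}$.

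By Lemma 7.1 we may now replace $\bar q$ by $e^{-mh\nu_{\mathsf p}}$. The total cost is $\lesssim Nh^2$, because all the matrices $K$ together have expected mass $\lesssim Nh$.

*Step 3: removing $y'$.* Fix $\mathsf p$, $v_\ell$ and the component of $\zeta$ along $u$. Let $\Xi(\vartheta,t)=x_b(t)-tv_\ell$, where $x_b(t)$ is the position of the ray. By (3.2), the measure $K^{y'}_{\mathsf p\ell}\,\mathfrak m(dz_\ell)$ is the image of
$$\mathbf 1_{m,c}\,B\,M(v_\ell)\,\mathbb P(d\zeta)\,dt\,d\omega\,dv_\ell$$
under $x_\ell=\Xi+\varepsilon\omega-y'$.

Up to an error $\varepsilon h^{-C}$, the derivatives $\partial_\vartheta\Xi$ span $e^\perp$, while $\partial_t\Xi=v_b-v_\ell$. Discard those $v_\ell$ for which $|(v_b-v_\ell)\cdot e|\le\delta^{1/10}$ at $\zeta=0$. For the others, $\|D\Xi^{-1}\|\le h^{-C}\delta^{-1/10}$.

Translation of $\Xi$ by $y'$ is then induced by a change of the variables $(\vartheta,t)$ which is within $h^{-C}\delta^{8-1/5}$ of the identity in $C^1$. This is much smaller than the range $\delta^7$ of $\vartheta$ and than the cells defining $m,c$. Therefore
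$$\int|K^{y'}_{\mathsf p\ell}-K^0_{\mathsf p\ell}|\,\mathfrak m(dz_\ell)\le h^{-C}\delta^{1/10}.$$
This proves (7.2).

*Step 4: proof of (7.3).* By Lemma 3.1 and (6.1), the mean of $\sum_{c,\mathsf p}\bar A_{\mathsf p\ell}$ given $z_\ell$ is $h^2\nu[\nu Me^{-mh\nu}](v_\ell)$, up to errors whose expected sum over $m,\ell$ is $\lesssim Nh^2$. This mean differs from $(\lambda_m-\lambda_{m-1})([v_\ell])$ by $\lesssim h^3$.

In the conditional variance, disjoint pairs contribute $\lesssim\varepsilon^{1/2}$ by Lemma 3.1. Overlapping pairs contribute at most $\delta^{-C}\varepsilon^{d-1}$ on average over $\ell$, by (7.4). ∎

## 8. Proof of molecular chaos

We show that true and ghost links have the same statistics. For a link $e$ from $i$ to $j$ in $\Gamma_k$, of step $m$ and mark $c$, put
$$\phi_e=\mathbf 1_{t_{k+m}\in I}\ \phi_{s_i(t_k),s_j(t_k)}\big(t_{k+m},\,[x_i]+mh[v_i],\,[v_i],\,[v_i]+c\big).$$
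With the sign of the link, define the $\mathcal G_k$-measurable variable
$$D_k=\sum_{e:\ 0\le m<m_0}\pm\,\phi_e\,q_i(m)\,q_j(m).$$
Let $D_k^{\rm first}$ and $D_k^{\rm last}$ be the parts with $m=0$ and $m=m_0-1$. Put
$$\Delta_k=(D_{k+1}-D_{k+1}^{\rm last})-(D_k-D_k^{\rm first}).$$

**Proposition 8.1.** *For all $k\ge0$,*
$$\mathbb E\big|\mathbb E[\Delta_k\mid\mathcal G_k]\big|\lesssim Nh^{3/2},\qquad\mathbb E\Delta_k^2\lesssim N^2h^2.$$

*Proof.* The *tree* of a link consists of the particles reached from its two ends by chains with steps in $[0,m)$, including the ends. It is *simple* if each particle is reached in only one way. By Lemma 3.3, each particle belongs to $\lesssim1$ trees.

*Exceptional links.* We discard a link if its tree, at $t_k$ or at $t_{k+1}$, is not simple or contains a particle irregular in step $k$. We also discard it if its tree at $t_{k+1}$ contains two particles that are not free.

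The expected number of such links is $\lesssim Nh^2$, by Lemmas 3.2(i), 3.4 and 3.5. Indeed, a regular particle that is not free has a crossing of step $-1$ in $Z(t_{k+1})$, and in a Poisson tree the vertices have such crossings independently, each with probability $\lesssim h$.

Finally, we discard all terms involving a ray linked to a particle which, at $t_k$, is irregular or reaches an irregular particle. By (6.2), this costs $\lesssim Nh^{3/2}$.

*Links with two free ends.* These are present at both times, and $\phi_e$ changes by $\lesssim h^2$. Since the tree is simple, $q_i(m)q_j(m)$ is an affine function of each of the numbers $\lambda_l([v_\ell])$ occurring in (7.1). This function maps the unit cube into $[0,1]$, so its first and mixed second derivatives are bounded.

In passing to $t_{k+1}$, each $\lambda_l$ is replaced by $\lambda_{l-1}$. In addition, at most one ray $b$ joins the tree. If it crosses $\ell$ in step $l$, it contributes a factor $1-q_b(l)+O(T^Ch)$. Up to this error, the variable indexed by $(\ell,l)$ therefore increases by
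$$\eta_{\ell,l}=\sum_{\mathsf p}q_{b_{\mathsf p}(0)}(l)\,\mathbf 1_{b_{\mathsf p}(0)\sim_l\,z_\ell}-(\lambda_l-\lambda_{l-1})([v_\ell]).$$
The second terms have total size $\lesssim h$ on one tree. Linearization thus costs $\lesssim h^2$, plus $\lesssim h$ if a ray is present. A ray is present for $\lesssim Nh$ links on average.

*Links with one end that is not free.* At time $t_k$ these have weight zero for $m\ge1$. At time $t_{k+1}$ they are the links of rays, and their weights are given by (7.1) for the ray, up to $O(T^Ch)$. The ray of $(i,j)$ carries the state $R(s_i,s_j)$, which is $\mathcal G_k$-measurable.

Collecting terms, we obtain, up to an error $\lesssim Nh^{3/2}$ in $L^1$,
$$\Delta_k=\sum_{\ell,l}G_{\ell,l}\,\eta_{\ell,l}+\sum_{\mathsf p}\ \sum_{e\in\Gamma(b_{\mathsf p}(0)),\ m<m_0}\pm\,\phi_e\,q_{b_{\mathsf p}(0)}(m)\,q_\ell(m).\tag{8.1}$$
In the last sum, $\ell$ is the other end of $e$. The coefficients $G_{\ell,l}$ are the sums of the derivatives above, weighted by $\pm\phi_e$, over all links with simple trees in $\Gamma_k$. They are $\mathcal G_k$-measurable, and $|G_{\ell,l}|\lesssim1$.

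Multiply (8.1) by the sign of $\mathbb E[\Delta_k\mid\mathcal G_k]$ and take expectations. By Proposition 6.1, we may replace $b_{\mathsf p}(0)$ by $b_{\mathsf p}(\zeta)$. The first sum is then $\lesssim Nh^2$, by (7.2) and (7.3).

In the second sum, fix $m$, $c$, the direction of the link and the two states. Up to $O(T^Ch^2)$, the factor $\phi_eq_\ell(m)$ is a function of $\mathsf p$ times a function of $\ell$, and it is the same for true and ghost links. So the sum is controlled by the norms $\|A^0-A^{\pm y}\|_\square$, and (7.2) applies. This proves the first estimate.

For the second, a link whose trees are simple and contain only free particles contributes $\lesssim h$ to $\Delta_k$. The number of other links is bounded, up to $T^C$, by the number of active pairs, irregular particles and non-simple trees. The number of active pairs has second moment $\lesssim N^2h^2$ by Lemma 3.1. The other two numbers are $\lesssim N$ and have mean $\lesssim Nh^2$. ∎

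*Proof of Theorem 2.1.* Let $k_0=\max(0,\lfloor h^{-1}\inf I\rfloor-m_0)$, and let $t_{k_1}$ be the first grid time after $I$. Then $D_{k_1}=0$, and
$$\sum_{k_0\le k<k_1}D_k^{\rm first}=D_{k_0}+\sum_{k_0\le k<k_1}\big(\Delta_k+D_{k+1}^{\rm last}\big).$$
By Proposition 8.1 and the orthogonality of martingale differences, $\mathbb E|\sum\Delta_k|\lesssim Nh^{1/2}$. By Lemmas 3.4 and 7.1, $\mathbb E|D_k^{\rm last}|\le CNhT^{-d-3}$.

If $k_0>0$, then $D_{k_0}=0$. If $k_0=0$, expand $\mathbb ED_0^2$ and apply Lemmas 3.1 and 3.4 with four roots. The terms factorize, and true and ghost links have the same intensity. Their weights differ only through the translation of $g^0$ by $y$. Hence $\mathbb E|D_0|\le Nh$.

Since $\varepsilon^{d-1}N\le T^d$, we conclude that
$$\varepsilon^{d-1}\,\mathbb E\Big|\sum_kD_k^{\rm first}\Big|\le CT^{-2}.$$

In $D_k^{\rm first}$ all the factors $q$ equal one. By Lemma 3.5, the true links give the sum over collisions in the theorem, up to an error $\lesssim Nh$.

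Now average over $y$ with density $\rho_\varepsilon$. A ghost link has $y=x_i+tv_i-x_j-tv_j+\varepsilon\omega$, so $dy=\varepsilon^{d-1}B\,dt\,d\omega$. The ghost links thus give the second term in the theorem, computed with free motion within each step and with a shift $\varepsilon\omega$. Only a fraction $O(h)$ of the particles collide in a step. By (3.1), both modifications can be removed at a cost $\lesssim Nh$. ∎

## 9. Global-in-time convergence proof

*Proof of Theorem 2.2.* We first consider arbitrary times $t_\varepsilon\ge0$. For $\psi\in C^1_c$, the oscillation of $\langle\pi_s,\psi\rangle$ on an interval $J$ is at most
$$C_\psi\big(|J|+\varepsilon^{d-1}\#\{\text{collisions in }J\}\big).$$
By Theorem 2.1 with $\phi=1$ and (3.1), this is $O(|J|)$ with probability tending to one. So the processes $\pi(t_\varepsilon+\cdot)$ are tight, with continuous limits. We may argue along a subsequence that converges almost surely, to $\tilde f$ say. By Lemma 3.1, $\sum_s\tilde f_s=M$.

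Apply Theorem 2.1 to $\phi_{s,s_*}=\psi_{R(s,s_*)}(t,x,v')-\psi_s(t,x,v)$. This gives the weak form of (2.1) with a mollified collision term. It remains to pass to the limit in that term.

Cut time into intervals of a small fixed length $a$. At the start of each, smooth $\pi_s$ at scale $\delta^9$ in $(x,v)$, and let the result evolve by free transport. A fraction $O(a)$ of the particles collide during the interval. By (3.1), using the transported densities therefore changes the collision term by $O(\sqrt a)+o(1)$ per unit time.

These densities are bounded in $L^2$, in probability, by Lemma 3.1. Velocity averages of $L^2$-bounded solutions of free transport are relatively compact in $L^2_{\rm loc}$ [12]. Their collision term thus converges to that of the freely transported $\tilde f$. The latter is within $O(a)$ of $\tilde f$ in $L^1$. Letting $a\to0$ shows that $\tilde f$ is a solution. This proves (i) and, for $t_\varepsilon=0$, the existence of $f$.

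Suppose that (ii) fails along some times $t_\varepsilon$. These times have no bounded subsequence, since on bounded intervals the limit is $f$ by Lemma A.1. So $t_\varepsilon\to\infty$, and every limit point is a solution on $\mathbb R$ with the conserved quantities of the data. By Lemma A.2, it is the equilibrium. By the same lemma, $f(t_\varepsilon)$ converges weakly to this equilibrium, a contradiction. ∎

*Proof of Theorem 2.3.* Let $\mathcal L\psi=\iint BM(v_*)(\psi(v')-\psi(v))\,d\omega\,dv_*$, and let $P_t$ be the semigroup generated by $v\cdot\nabla_x+\mathcal L$. Put $a=\min(t,T^{3/4})$.

Apply Theorem 2.1 on $[t-a,t]$ to the collisional increments of $\frac12P_{t-t'}\psi$, where $t'$ is the running time. These are admissible by Lemma A.3. The state of the partner plays no role. By a second moment computation using Lemma 3.1, the mollified distribution of partners may be replaced by $M$, with error at most $\delta^{-C}\varepsilon^{1/4}$. Hence
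$$\mathbb E\big|\langle\pi_s(t),\psi\rangle-\langle\pi_s(t-a),P_a\psi\rangle\big|\le C/T.$$

If $a=t$, we conclude by the law of large numbers at time zero. Otherwise, by Lemma A.3, $P_a\psi$ is within $CL^{d/2}e^{-cT^{1/4}}$ of a constant in $L^2(M\,dx\,dv)$. Both $\mathbb E\pi_s$ and $f_s$ are bounded by $M$, and both masses are conserved. The result again follows from time zero. ∎

## Appendix A. The limit equations

Write $f_s=g_sM$. Then (2.1) reads
$$(\partial_t+v\cdot\nabla_x+\nu)g_s=Q_s^+:=\sum_{R(a,b)=s}\iint BM(v_*)\,g_a(v')g_b(v_*')\,d\omega\,dv_*,$$
with $0\le Q_s^+\le\nu$.

**Lemma A.1.** *Solutions are determined by their initial data.*

*Proof.* For two solutions, put $e=\sum_s\int M|g_s-\tilde g_s|$. The equation gives $e'\le\sum_s\int\nu M|g_s-\tilde g_s|$. Since $|g_s-\tilde g_s|\le1$ and $M$ is Gaussian, this is at most $Ce\log(C/e)$. Apply Osgood's lemma. ∎

**Lemma A.2.** *Under the hypotheses of Theorem 2.2(ii), the equilibrium is the only solution on $\mathbb R$ with the given conserved quantities, and $f(t)$ converges weakly to it.*

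*Proof.* Velocity averages of a weakly convergent sequence of solutions converge strongly [12]. So the products $g_s(v)g_{s_*}(v_*)$ converge weakly, and the limit is a solution. Along a subsequence, the velocity profiles converge weakly at almost every $(t,x)$. The gain operator maps bounded weakly convergent sequences of profiles to sequences that converge in $L^1_{\rm loc}$ [15]. Thus $Q^+$ converges strongly.

A solution on $\mathbb R$ satisfies
$$g_s(t,x,v)=\int_0^\infty e^{-\nu a}Q_s^+(t-a,x-av,v)\,da.$$
Its time translates are therefore strongly compact.

Let $H=\sum_s\int Mg_s\log g_s$, which is bounded. Test the equation with $\log(g_s+\eta)$, symmetrize using reversibility, and let $\eta\to0$. This gives
$$H'\le-c\sum_{s,s_*}\int BM(v)M(v_*)\big(g_s(v)g_{s_*}(v_*)-g_{s'}(v')g_{s_*'}(v_*')\big)^2 .$$
So limits of translates as $t\to\pm\infty$ have no dissipation.

If there is no dissipation, the terms with $s=s_*$ show that each $f_s$ is zero or Maxwellian in $v$ [6]. Distinct Maxwellians are linearly independent and $\sum_sf_s=M$, so $f_s=n_s(t,x)M$. Free transport then forces $n_s$ to be constant. Such a solution is the equilibrium.

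By strong compactness, $H$ thus has the same limit at $+\infty$ and at $-\infty$. The dissipation vanishes identically, which proves the first claim. The second follows, because weak limits of $f(t+\cdot)$ are solutions on $\mathbb R$. ∎

**Lemma A.3.** *If $\|\psi\|_{W^{1,\infty}}\le1$, then $\operatorname{Lip}P_t\psi\le C(1+t)$ and $|\partial_tP_t\psi|\le C(1+|v|)$. If $\psi$ has mean zero, then $\|P_t\psi\|\le Ce^{-ct/L^2}\|\psi\|$ in $L^2(M\,dx\,dv)$.*

*Proof.* Couple two jump processes by using the same $(v_*,\omega)$ whenever possible. While they stay coupled, the difference of their velocities does not grow, and they decouple at rate at most $C|v-\tilde v|$. Together with translation invariance and the equation, this proves the pointwise bounds.

For the decay we use the method of [10]. The operator $\mathcal L$ is self-adjoint on $L^2(M)$, with kernel the constants and a spectral gap (see [4]). For the Fourier mode $\psi_k$ of $P_t\psi$, put $a=\int\psi_kM$, $j=\int v\psi_kM$ and $\psi_k^\perp=\psi_k-a$. Then
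$$\frac d{dt}\|\psi_k\|^2\le-c\|\psi_k^\perp\|^2,\qquad\frac d{dt}\operatorname{Re}(ik\cdot j\,\bar a)\le-\tfrac12|k|^2|a|^2+C(1+|k|^2)\|\psi_k^\perp\|^2 .$$
Add a small multiple of $(1+|k|^2)^{-1}$ times the second inequality to the first. This gives decay at rate $c\min(|k|^2,1)\ge c/L^2$ for $k\ne0$. For $k=0$ the spectral gap suffices. ∎
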